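\documentclass[a4paper]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{fullpage}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\DeclareMathOperator{\cost}{cost}
\DeclareMathOperator{\cov}{cov}
\DeclareMathOperator{\conn}{conn}
\newcommand{\OPT}{\mathrm{OPT}}
\newcommand{\e}{\varepsilon}
\newcommand{\ff}{\mathrm{f}}

\title{A Constant-Factor Approximation for Min-Sum Clustering with Outliers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

Min-sum clustering asks for $k$ clusters that minimize the sum of the distances between points of the same cluster.
A few remote points can dominate this objective, so it is natural to require that only $m$ of the $n$ input points be clustered.
When $k$ is part of the input, the known constant-factor algorithm for this problem discards up to $\e m$ more points than the optimum.

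We give a deterministic polynomial-time algorithm that achieves a constant factor in every metric space, with no extra outlier and no extra cluster.
The cost of a point is a distance to the empirical measure of its cluster.
We replace it by a weighted distance to a single point, and we perturb the weights with the scale so that errors do not accumulate from one cluster size to the next.

\section{Introduction}

The min-sum objective goes back to Sahni and Gonzalez~\cite{SG}.
It has approximation schemes when the number $k$ of clusters is fixed or small~\cite{FKKR,KLRSZ}.
For general $k$ and no outliers, Bartal, Charikar and Raz~\cite{BCR} obtained a factor $O(\e^{-1}\log^{1+\e}n)$, as well as a constant factor with $O(k)$ clusters.
The best published factor with $k$ clusters is $O(\log n)$~\cite{BFSS}, and a factor below $1.415$ is NP-hard under randomized reductions~\cite{CKL}.
Banerjee, Ostrovsky and Rabani~\cite{BOR} studied the version with outliers.
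They cluster $(1-\e)m$ points at $O(\e^{-3})$ times the optimal cost for $m$ points.
For $k$-median, the corresponding violation was removed by Chen~\cite{Chen} and later by Krishnaswamy, Li and Sandeep~\cite{KLS}.
For min-sum clustering it has remained.

There are two obstacles.
First, a point pays its distance multiplied by the size of its cluster, so the triangle inequality fails between clusters of different sizes.
Second, the optimum is unstable in both budgets.
Take $k+1$ distant groups of $N$ almost coincident points, and let $m=kN+1$.
Every solution must mix two groups, yet one more cluster or one more outlier makes the cost almost zero.
We overcome both obstacles.

\begin{theorem}\label{tMain}
There is a deterministic polynomial-time algorithm that, given a finite metric space and integers $k$ and $m$, finds at most $k$ disjoint clusters containing at least $m$ points whose min-sum cost is within an absolute constant factor of the optimum.
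\end{theorem}

\paragraph{Contributions:}
\begin{enumerate}
\item \textbf{A rounding by perturbed distances that pays for every cluster exactly.}
It loses a constant on the distances and nothing on the number of clusters or of covered points.
\item \textbf{An exchange theorem for solutions that cover different sets.}
It removes extra clusters from a cheap solution without uncovering more points than it covers anew.
\item \textbf{A structure theorem for the remaining instances.}
If the Lagrangian method is one cluster short at two different prices, then the optimum is rigid and a dynamic program approximates it.
\end{enumerate}

\paragraph{Overview of the paper}
The quantity used throughout is the following.

\begin{definition}
For a point $x$ and a finite set $C$, let $D(x,C)=\sum_{y\in C}d(x,y)$.
\end{definition}

The ratio $D(x,C)/|C|$ is the first-order version of the distance to the empirical measure of $C$~\cite{CCM}, with mass parameter $1$.
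We take two ideas from the work of Buchet, Chazal, Oudot and Sheehy on the persistent homology of such functions~\cite{BCOS}.
The first is that, in any metric space, a distance to a measure is approximated by a weighted distance to the data points.
The second, which originates in~\cite{Sheehy}, is to add to each point a weight depending on the scale, so that replacing a point by a nearby one never increases a perturbed distance.

Section~\ref{sRound} uses the second idea to round a dual solution.
The reduction to stars is due to Guttmann-Beck and Hassin~\cite{GH}, the dual ascent follows~\cite{JV,BCR,BOR}, and the stopping rule is from~\cite{CKMN}.
In~\cite{BOR}, large clusters are opened first, and points blocked by a much larger cluster may have to be discarded.
We open small clusters first and let later clusters take points back.
A point can then be replaced once for each cluster size, and the perturbation prevents the loss of a logarithmic factor.

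Section~\ref{sExchange} combines a solution with too many clusters and a solution with too few.
This is the role of bi-point rounding in~\cite{JV}.
Section~\ref{sStalled} treats the case where a single extra cluster cannot be removed in this way.
Separating this case from the others is an idea of Chen~\cite{Chen}; see also~\cite{LS}.

\section{Background}

Let $(X,d)$ be a metric space with $n$ points and rational distances.
For a function $\alpha$ on $X$, we write $\alpha(S)=\sum_{j\in S}\alpha_j$, and we write $x_+=\max(x,0)$.

\paragraph{Solutions\\}
The cost of a set $C$ is $\cost(C)=\sum_{\{x,y\}\subseteq C}d(x,y)$.
A \emph{solution} $A$ is a family of disjoint nonempty subsets of $X$, called clusters.
We write $|A|$ for their number, $\cov(A)$ for their union, $\cost(A)$ for the sum of their costs, and $A(j)$ for the cluster of $j$.
The \emph{price} of $j$ is $D(j,A(j))$, so the prices add up to $2\cost(A)$.
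A solution is \emph{feasible} if $|A|\le k$ and $|\cov(A)|\ge m$.

Deleting points never increases the cost, so we fix an optimal solution $A^*$ that covers exactly $m$ points.
We assume $m>k$, since otherwise its cost $\OPT$ is zero.
We also assume that we know $U$ with $\OPT\le U<2\,\OPT$.
This is justified by trying all relevant powers of two and keeping the cheapest feasible output.
All constructions below take polynomial time.

\paragraph{Distance to a cluster\\}
Part (ii) of the next lemma is the analog for $D$ of the power distance approximation of~\cite{BCOS}.

\begin{lemma}\label{lBasic}
Let $C\subseteq X$ be nonempty and let $x,y\in X$.
\begin{enumerate}
\item[(i)] $|C|\,d(x,y)\le D(x,C)+D(y,C)$.
\item[(ii)] $D(x,C)\le\min_{p\in C}\big(|C|\,d(x,p)+D(p,C)\big)\le 3D(x,C)$.
\item[(iii)] $\cost(C)\le|C|\,D(x,C)$, and some $c\in C$ satisfies $|C|\,D(c,C)\le2\cost(C)$.
\item[(iv)] For every integer $h\ge1$, one can split $C$ into at most $h$ parts of total cost at most $\cost(C)/h$.
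\end{enumerate}
\end{lemma}

\begin{proof}
The triangle inequality gives (i) and the first inequalities of (ii) and (iii).
The second ones follow by averaging over the points of $C$.
For (iv), insert the points one by one, each into the part where it adds the least cost.
\end{proof}

\paragraph{Facility location with multipliers\\}
Consider facilities $(c,\sigma)$, each with a nonnegative fee, where serving a client $j$ from $(c,\sigma)$ costs $\sigma d(j,c)$.
The following adapts~\cite{JV,CKMN}; only the order of the pruning changes.

\begin{lemma}\label{lFL}
The minimum total of fees and service costs needed to serve $q$ clients can be approximated within a factor $5$.
\end{lemma}

\begin{proof}
Guess the largest fee in the optimum and delete the facilities with a larger fee.
Raise the values $\beta_j$ of the unfrozen clients uniformly from $0$.
Client $j$ contributes $(\beta_j-\sigma d(j,c))_+$ to $(c,\sigma)$, and a facility is tight when the contributions equal its fee.
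Whenever a tight facility has unfrozen clients with $\beta_j\ge\sigma d(j,c)$, freeze all of them and call it their witness.
Stop at the first such event that brings the number of frozen clients to $q$ or more.
We serve the set $F$ of clients frozen earlier, and $q-|F|$ clients of the last event.
These have the $q$ smallest values, and no fee is overpaid, so their values add up to at most the optimum.

Open the last facility, which serves each of its clients at cost at most $\beta_j$.
Scan the witnesses of $F$ by increasing $\sigma$, and open those that share no positive contributor with one opened earlier in the scan.
Their fees total at most $\beta(F)$.
If the witness $(c,\sigma)$ of $j$ is not opened, it shares a contributor $p$ with an open $(c',\sigma')$, where $\sigma'\le\sigma$ and $\beta_p\le\beta_j$.
Then $\sigma'd(j,c')\le\beta_j+2\beta_p\le3\beta_j$.
The total is at most four times the optimum plus one fee.
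\end{proof}

\section{Rounding with Perturbed Distances}\label{sRound}

A \emph{star} is a pair $(c,\sigma)$ with $c\in X$ and $\sigma\in\{1,2,4,\dots\}$ at most $16n$.
The parameter $\lambda>0$ is the price of a cluster.

\begin{definition}
A \emph{$\lambda$-certificate} on $Y\subseteq X$ gives, for each $j\in Y$, a number $\alpha_j$, a star $(c_j,\sigma_j)$ and a set $S_j\subseteq Y$ of at most $\sigma_j$ points, such that
\[
\sigma_jd(i,c_j)\le\alpha_i\le\alpha_j\quad\text{for all }i\in S_j\cup\{j\},
\qquad\text{and}\qquad
\sum_{i\in S_j}\big(\alpha_i-\sigma_jd(i,c_j)\big)\ge\lambda .
\]
\end{definition}

\begin{theorem}\label{tRound}
From a $\lambda$-certificate on $Y$ one can compute a solution $B$ with $\cov(B)=Y$ and
\[
\lambda|B|+\tfrac1{512}\cost(B)\le\alpha(Y).
\]
\end{theorem}

We first describe the rounding and its potential, then prove the theorem, and finally construct certificates.

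\subsection{Perturbed distances}

Let $t_j$ be the least number of the form $2^i$, $i\in\mathbb Z$, with $t_j\ge\alpha_j$.
Then $\alpha_j>t_j/2$ and $\sigma_jt_j\ge\lambda$.
The \emph{phase} of $j$ is $(\sigma_j,t_j)$.
We process the phases in lexicographic order and maintain a solution in which each covered point is a \emph{payer} or a \emph{guest}.
A payer has mass $m_j=8$, value $w_j=\alpha_j$ and perturbation $e_j=0$.
A guest has $m_j=1$, $w_j=t_j/4$ and $e_j=4t_j/\sigma_j$.
The perturbed distance is
\[
\ff(j,y)=d(j,y)+e_j+e_y-\begin{cases}16\,t_jt_y/\lambda&\text{if $j$ and $y$ are guests,}\\0&\text{otherwise.}\end{cases}
\]
Let $\psi(j,y)=m_jm_y\,\ff(j,y)_+$, and let $\Psi$ be the sum of $\psi$ over the pairs that lie in a common cluster.
If $N$ clusters have been opened so far, the potential is
\[
\Phi=\sum_{j\text{ covered}}w_j-\lambda N-\Psi/512 .
\]

In phase $(\sigma,t)$, put $\rho=t/\sigma$.
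Among the triples $(c_j,\sigma,S_j)$ of the points of this phase, choose a maximal family with pairwise disjoint sets.
Assign each point $l$ of the phase to the chosen triple whose set contains it, if there is one, and otherwise to one whose set meets $S_l$.
Thus the points of a chosen set are within $\rho$ of its center, and the assigned points are within $3\rho$.

We treat the chosen triples $(c,\sigma,S)$ one at a time.
Let $H$ be the set of uncovered points assigned to the triple, and let $Z$ be the set of covered points of $S$.
For $q\in Z$, in cluster $C$, let $r_q$ be the sum of $\psi(q,y)$ over $y\in C\setminus S$ and, if $q$ is a guest, also over the payers $y\in C\cap S$.
\begin{itemize}
\item \emph{Attach.} If some $q\in Z$ has $r_q<512\,w_q$, add the points of $H$ as guests to the cluster of $q$.
\item \emph{Open.} Otherwise, remove the points of $Z$ from their clusters and open a cluster with payers $S$ and guests $H\setminus S$.
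\end{itemize}
A point becomes a guest only in its own phase, and a cluster never has more than $\sigma$ payers.
By the assignment rule, every guest $q\in Z$ comes from an earlier phase.
Since $t_q\le t$, either $t_q\le t/2$, or $t_q=t$ and $e_q\ge8\rho$.

The next lemma says that a new guest can stand in for an old point.

\begin{lemma}\label{lProject}
Regard the points of $H$ as guests.
Let $l\in H$ and $q\in Z$.
\begin{enumerate}
\item[(a)] If $y$ is another guest in $S\cup H$, then $\ff(l,y)\le0$.
If $y$ is a payer in $S$, then $\ff(l,y)\le8\rho$.
\item[(b)] Let $y\ne q$ be covered.
Then $\ff(l,y)\le\ff(q,y)+8\rho$.
If $y$ is a guest, or if $q$ is a guest with $t_q=t$, then $\ff(l,y)\le\ff(q,y)$.
\end{enumerate}
Part (a) also holds when $Z$ is empty.
\end{lemma}

\begin{proof}
Every guest $y$ has $1/\sigma\le1/\sigma_y\le t_y/\lambda$, so $\rho\le tt_y/\lambda$.
A guest $y\in S\cup H$ has $t_y\le t$, so $e_y\le4tt_y/\lambda$.
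As $d(l,y)\le6\rho$ and $e_l=4\rho$, we get $\ff(l,y)\le(14-16)\,tt_y/\lambda$.
For a payer $y\in S$, we have $d(l,y)+e_l\le8\rho$.
This proves (a).

For (b), note that $d(l,q)+e_l\le8\rho$ and that the subtracted term is at least as large for $l$ as for $q$.
Hence $\ff(l,y)\le\ff(q,y)+8\rho-e_q$.
This settles the general bound, and also the case of a guest $q$ with $t_q=t$.
In the remaining case $y$ is a guest, and $q$ is a payer or has $t_q\le t/2$.
The subtracted term then grows by at least $8tt_y/\lambda\ge8\rho$.
\end{proof}

\begin{lemma}\label{lPotential}
Neither step decreases $\Phi$.
\end{lemma}

\begin{proof}
A new guest brings the value $t/4$, so it can afford to add $128t$ to $\Psi$.
Pairs of new guests add nothing, by Lemma~\ref{lProject}(a).

Consider an attachment to the cluster $C$ of $q$, and let $x=\sum_{y\in C}\psi(l,y)$ for some $l\in H$.
We apply Lemma~\ref{lProject}, noting that an error of $8\rho$ on each of at most $\sigma$ payers totals at most $64t$.
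If $q$ is a guest with $t_q=t$, then $x\le r_q<128t$.
If $q$ is a guest with $t_q\le t/2$, then $x\le r_q+64t<128t$.
If $q$ is a payer, then $x\le r_q/8+64t<128t$.

Consider an opening.
No pair is counted twice in $\sum_{q\in Z}r_q$, so removing $Z$ lowers $\Psi$ by at least $512\,w(Z)$ and does not decrease $\Phi$.
The new payers bring $\alpha(S)-\lambda$ and add
$64\cost(S)\le64\,\sigma D(c,S)\le64(\alpha(S)-\lambda)$ to $\Psi$.
Each new guest adds at most $64t$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{tRound}]
At the end all of $Y$ is covered and $\Phi\ge0$.
For a cluster $C$, let $\Psi_C$ be its share of $\Psi$, and let $T_C$ be the sum of $t_j$ over its guests.
Then $\cost(C)\le\Psi_C+8T_C^2/\lambda$.
Split $C$ into at most $1+\lfloor T_C/(8\lambda)\rfloor$ parts by Lemma~\ref{lBasic}(iv).
Their cost is at most $\Psi_C+64T_C$.
With $T=\sum_CT_C$, the resulting solution satisfies
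\[
\lambda|B|+\tfrac1{512}\cost(B)\le\lambda N+\tfrac{\Psi}{512}+\tfrac T4\le w(Y)+\tfrac T4\le\alpha(Y).\qedhere
\]
\end{proof}

\subsection{Dual ascent}

We raise the values $\alpha_j$ of all unfrozen points of $X$ uniformly from $0$, subject to
\begin{equation}\label{eDual}
\sum_{i\in S}\big(\alpha_i-\sigma d(i,c)\big)\le\lambda\qquad\text{for every star $(c,\sigma)$ and every $S$ with $|S|\le\sigma$.}
\end{equation}
An \emph{event} is an equality in~\eqref{eDual} for a set $S$ containing unfrozen points, which we then freeze.
Simultaneous events are treated one at a time.
All terms of such an equality are nonnegative, since a negative term could be removed.
For each star and each number of unfrozen points in $S$, the best $S$ is found by sorting, so the next event can be computed.

We stop at the first event that brings the number of frozen points to $m$ or more.
Let $\gamma$ be its time, $F$ the set of points frozen before it, and $R$ the set of points it freezes.
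Put
\[
r=m-|F|,\qquad G=\lambda/\gamma .
\]
Then $1\le r\le|R|$, $G\le n$, and $\alpha_j=\gamma$ outside $F$.
The events give $\lambda$-certificates on $F$, on $F\cup R$, and on $\{j:\alpha_j\le\gamma_0\}$ for any $\gamma_0<\gamma$.
By Lemma~\ref{lBasic}(iii), any $q$ points of $R$ form a cluster of cost at most $\gamma q$.

For a cluster $C$, apply~\eqref{eDual} with $|C|\le\sigma<2|C|$ and the center of Lemma~\ref{lBasic}(iii).
This gives $\alpha(C)\le\lambda+4\cost(C)$.
So every solution $A$ satisfies
\begin{equation}\label{eWeak}
\alpha(F)+\gamma\big(|\cov(A)|-|F|\big)+\sum_{j\notin\cov(A)}(\gamma-\alpha_j)=\alpha(\cov(A))\le\lambda|A|+4\cost(A).
\end{equation}
In particular, $\alpha(F)+\gamma r\le\lambda k+4U$.
Let $B^0_\lambda$ be the rounding of $F$, and let $B_\lambda$ be $B^0_\lambda$ with one more cluster made of $r$ points of $R$.
Then $B_\lambda$ covers exactly $m$ points, and
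\begin{equation}\label{eLag}
0\le\cost(B_\lambda)\le512\,\lambda\,(k+1-|B_\lambda|)+2048\,U .
\end{equation}

\begin{definition}
A solution $A$ is \emph{$\lambda$-good} if it is feasible and $\cost(A)\le1024\,\lambda\,(k+1-|A|)$.
A price $\lambda\ge100U$ is \emph{stalled} if $|B^0_\lambda|=k$ and $|R|\ge0.95\,G$.
\end{definition}

\begin{lemma}\label{lStall}
If $\lambda\ge100U$ is not stalled, one can compute a $\lambda$-good solution.
If it is stalled, then $\alpha(F)\ge\lambda k$, $\gamma r\le4U$, $\cost(B^0_\lambda)\le2048U$, and every solution $A$ satisfies
\begin{equation}\label{eStall}
\lambda(k-|A|)+\gamma\big(|\cov(A)|-|F|\big)+\sum_{j\notin\cov(A)}(\gamma-\alpha_j)\le4\cost(A).
\end{equation}
\end{lemma}

\begin{proof}
We have $|B^0_\lambda|\le k$ because $\alpha(F)<\lambda(k+1)$.
If $|B^0_\lambda|<k$, then $B_\lambda$ is $\lambda$-good by~\eqref{eLag}.
If $|R|<0.95G$, then $\alpha(F\cup R)<\lambda(k+1)$, and the rounding of $F\cup R$ is $\lambda$-good.
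In the stalled case, Theorem~\ref{tRound} gives $\lambda k+\cost(B_\lambda^0)/512\le\alpha(F)$, and the claims follow from~\eqref{eWeak}.
\end{proof}

\section{Exchanging Clusters between Two Solutions}\label{sExchange}

A good solution may be expensive if it has far fewer than $k$ clusters.
This section shows how to make use of the spare clusters.
We fix $K=1000$.

\begin{theorem}\label{tExchange}
Let $B$ cover exactly $m$ points with $k+t$ clusters, and let $A$ cover at least $m$ points with $k-T$ clusters, where $t\ge1$ and $T\ge40K^2t$.
Then one can compute a feasible solution of cost $O\big(\cost(B)+\frac tT\cost(A)\big)$.
\end{theorem}

The proof uses a forest that records which clusters of $A$ are needed to close a cluster of $B$.

\subsection{The exchange forest}

Let $A$ and $B$ be any two solutions.
A point $j$ covered by both is \emph{up} if $|B(j)|\le|A(j)|$, and \emph{down} otherwise.
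For a set $Z$ of nodes in a forest, $N(Z)$ denotes the set of their neighbors.

\begin{lemma}\label{lForest}
One can compute a rooted forest on the disjoint union of $A$ and $B$, with all edges between $A$ and $B$, and node weights $W\ge0$ of total at most $10(\cost(A)+\cost(B))$, with the following properties.
\begin{enumerate}
\item[(a)] A cluster of $A$ is a root exactly when it has no up point.
A cluster of $B$ is a root exactly when it has no down point.
\item[(b)] For all $Z\subseteq B$ and $O\subseteq A$, one can compute a solution with at most $|B|-|Z|+|O\cup N(Z)|$ clusters and cost at most $\cost(B)+W(Z)+W(O)$.
It covers $\cov(B)$, except for the sets $C\setminus\cov(A)$ with $C\in Z$, together with the sets $a\setminus\cov(B)$ with $a\in O$.
\end{enumerate}
\end{lemma}

\begin{proof}
Call \emph{piece} the set of up points of a cluster of $A$, or the set of down points of a cluster of $B$.
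Choose an independent uniform representative in each nonempty piece, and let $\varphi(j)$ be the representative of the piece of $j$.
The parent of $a\in A$ is the cluster of $B$ containing the representative of its up points.
The parent of $C\in B$ is the cluster of $A$ containing the representative of its down points.
Sizes do not increase toward a parent, and they decrease strictly from $B$ to $A$.
Hence there is no cycle, and (a) holds.

For (b), keep the clusters of $B\setminus Z$ and start a new cluster for each $a\in O\cup N(Z)$.
If $a\in O$, put $a\setminus\cov(B)$ in it.
For $C\in Z$, send the down points of $C$ to the new cluster of its parent.
Send an up point $j\in C$ to the new cluster of $A(j)$ if there is one.
Otherwise the parent of $A(j)$ is not in $Z$, and we send $j$ there.

The new cluster of $a$ is contained in the set $\Gamma_a$ formed by $a\setminus\cov(B)$, the up points of $a$, and the down points of its children.
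The points added to a kept cluster $C$ lie in the set $\Gamma_C$ of up points of its children.
The increase in cost is therefore covered by terms of
\[
\Sigma=\sum_{a\in A}\cost(\Gamma_a)+\sum_{C\in B}\cost(\Gamma_C)+\sum_{j\text{ up}}D\big(j,B(\varphi(j))\big).
\]
Charge each distance in the first two sums to one of its endpoints, and each term of the last sum to $j$.
A term is incurred only if the charged point $j$ is moved or added.
Pass the charge to the node $B(j)$, or to $A(j)$ if $j\notin\cov(B)$.
This defines $W$, of total $\Sigma$.

We bound the expectation of the first sum.
For this sum only, regard each point of $\cov(A)$ that is not down as a piece by itself.
Pairs inside a piece cost at most $\cost(B)$ in total.
For the other pairs, use
$d(j,y)\le d(j,\varphi(j))+d(\varphi(j),\varphi(y))+d(\varphi(y),y)$.
Each point of a piece $Q$ represents $|Q|$ points with probability $1/|Q|$.
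So the middle terms have expected total at most $\cost(A)$.
For the same reason, given $\varphi(j)$, the expected number of points of other pieces that are grouped with $j$ is at most $|A(\varphi(j))|$.
This is at most $|B(j)|$ when $j$ is down.
By Lemma~\ref{lBasic}(i), the outer terms contribute at most
\[
\sum_{j\text{ down}}\mathbb E\big[D(j,B(j))+D(\varphi(j),B(j))\big]\le4\cost(B).
\]
The first sum thus has expectation at most $\cost(A)+5\cost(B)$.
The same argument with the roles exchanged bounds the second by $\cost(B)+5\cost(A)$.
Finally, for an up point $j$ with $v=\varphi(j)$, we have $D(j,B(v))\le|A(j)|\,d(j,v)+D(v,B(v))$.
So the third sum has expectation at most $4\cost(A)+2\cost(B)$.
Every term depends on at most two representatives, and the method of conditional expectations finds a choice with $\Sigma\le10(\cost(A)+\cost(B))$.
\end{proof}

The \emph{excess} of a tree is its number of nodes in $B$ minus its number of nodes in $A$.
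A set $Z\subseteq B$ is \emph{saving} if $|N(Z)|<|Z|$.
Applying Lemma~\ref{lForest}(b) to a union of $u$ disjoint saving sets, with $O=\emptyset$, removes at least $u$ clusters.

\begin{lemma}\label{lPair}
One can find at least $(|B|-|A|)/2$ disjoint saving sets.
\end{lemma}

\begin{proof}
Going up from the leaves, we build in the subtree of each node $x$ some number $h(x)$ of disjoint saving sets, and possibly one more disjoint \emph{pending} set $Z_x$.
If $x\in B$, we require $x\in Z_x$ and that $Z_x$ have fewer than $|Z_x|$ neighbors other than the parent of $x$.
If $x\in A$, we require $x\in N(Z_x)$ and $|N(Z_x)|\le|Z_x|$.

At $x\in A$, pair up the pending sets of the children.
The union of each pair is saving, and an unpaired set becomes $Z_x$.
At $x\in B$, if every child has a pending set, let $Z_x$ be their union together with $x$.
Let $\chi(x)\in\{0,1\}$ indicate whether $Z_x$ exists.
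By induction, the excess of the subtree is at most $2h(x)+\chi(x)$ for $x\in B$, and at most $2h(x)+\chi(x)-1$ for $x\in A$.
The pending set of a root in $B$ is saving.
So each tree yields at least half its excess.
\end{proof}

We also need to add points that are close to an existing cluster.

\begin{lemma}\label{lAttach}
Let $B$ have all prices at most $\theta$ and all clusters of size at least $g/2>0$.
Suppose that each of $L$ uncovered points $j$ has a cluster $C_j\in B$ with $D(j,C_j)\le\theta$, and let $M\ge1$.
These points can be covered by enlarging the old clusters and creating at most $L/\lceil Mg\rceil$ new ones.
Afterwards all prices are at most $5M\theta$, and the cost has grown by at most $5M\theta L$.
\end{lemma}

\begin{proof}
For each $C$, cut the points with $C_j=C$ into new clusters of size $\lceil Mg\rceil$, and add the fewer than $Mg$ remaining ones to $C$.
By Lemma~\ref{lBasic}(i), these points and the points of $C$ are pairwise within $2\theta/|C|\le4\theta/g$.
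So every price is at most $\theta+4M\theta$.
\end{proof}

\subsection{Savings or gains}

We return to the setting of Theorem~\ref{tExchange} and put $\mu=\cost(A)/T+\cost(B)/t$.
The goal is a feasible solution of cost $O(t\mu)$.
A scale $g$ is the number of points that we consider to be worth one cluster.

\begin{lemma}\label{lDich}
For every $g\ge1/100$, one can compute a feasible solution of cost $O(t\mu)$, or one of the following.
\begin{enumerate}
\item[(S)] An integer $\tau\ge Kt$ and a solution $A'$ of cost $O(\tau\mu)$, with $|A'|\le|B|-\tau$ and $|\cov(B)\setminus\cov(A')|\le4\tau g$.
\item[(G)] A solution $B'$ of cost $O(t\mu)$, with $|B'|\le k+6t$, $|\cov(B')|\ge m+2Ktg$ and $|\cov(B')\setminus\cov(B)|\le6Ktg$.
\end{enumerate}
If $g>n$, the outcome is (S).
\end{lemma}

\begin{proof}
Let $\theta=4\mu/g$ and $\e=1/(10K)$.

\medskip\noindent\textbf{Step 1: trimming.}
Delete from $B$ the points of price above $\theta$.
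There are at most $tg/2$ of them.
If at least $Kt$ clusters now have fewer than $g$ points, delete $Kt$ of them to obtain (S).
This happens when $g>n$, since $|B|\ge T$.
Otherwise delete all such clusters.
The result $B_1$ has more than $k-Kt$ clusters and has lost at most $(K+1)tg$ points.

Likewise, delete from $A$ the at most $Tg/2$ points of price above $\theta$, and then the clusters with fewer than $g/2$ points.
The result $A_1$ has $k-x$ clusters for some $x\ge T$, and it covers at least $m-xg/2$ points.

\medskip\noindent\textbf{Step 2: extending $A_1$.}
Suppose that $C\in B_1$ has a down point $v$ with respect to $A_1$.
By Lemma~\ref{lBasic}, every $j\in C$ satisfies $D(j,A_1(v))\le|C|\,d(j,v)+\theta\le3\theta$.
Let $L$ be the number of points of such clusters that $A_1$ does not cover.
Add them to $A_1$ by Lemma~\ref{lAttach} with $M=1/\e$, and call the result $A_2$.
It has at most $k-x+\e L/g$ clusters, and its prices are $O(\theta)$.
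Put $\Theta=x+L/g$.
Then $\e\Theta\ge4Kt$ and $\cost(A_2)+\cost(B_1)=O(\Theta\mu)$.

From now on, up and down refer to $A_2$ and $B_1$, and we use their exchange forest.
Since the clusters of $A_1$ only grew, every non-root cluster of $B_1$ is contained in $\cov(A_2)$.

\medskip\noindent\textbf{Step 3: loose points.}
If $a\in A_2$ is not a root, call all points of $a\setminus\cov(B_1)$ \emph{loose}.
For an up point $v\in a$, they satisfy $D(j,B_1(v))\le|a|\,d(j,v)+\theta=O(\theta)$.
If $a$ is a root, cut $a\setminus\cov(B_1)$ into packets of $\lceil Kg\rceil$ points, also called loose, and a remainder.
The size of the remainder is less than $Kg$, and we call it the \emph{gain} of $a$.

Suppose that there are at least $4Ktg$ loose points.
Select $\lceil4Ktg\rceil\le5Ktg$ of them, breaking at most one packet.
Add the selected packets to $B_1$ as clusters, and add the other selected points by Lemma~\ref{lAttach} with $M=K$.
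This creates at most $4t+1$ clusters and costs $O(\theta)$ per point, which gives (G).
We may therefore assume that there are fewer than $\e\Theta g$ loose points.

\medskip\noindent\textbf{Step 4: cheap savings.}
Temporarily delete the roots that belong to $B_1$, and let $s$ be the sum of the positive excesses of the remaining trees.
If $s\ge\e\Theta$, let $Z$ be the set of nodes of $B_1$ in the trees of positive excess.
Lemma~\ref{lForest}(b) uncovers no further point and gives (S) with $\tau=s$.

In the full forest, call a tree a \emph{closing} if its root $C$ is in $B_1$ and its excess is positive.
Its \emph{loss} is $|C\setminus\cov(A_2)|$.
If at least $\e\Theta$ closings have loss at most $2g$, putting their nodes of $B_1$ in $Z$ gives (S), with $\tau$ their number.
Assume that neither case occurs, and discard the closings of loss at most $2g$.

\medskip\noindent\textbf{Step 5: balancing.}
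A tree rooted in $A_2$ is an \emph{opening} if its excess is negative, and is \emph{free} otherwise.
Its gain is that of its root.
To perform a closing, put its nodes of $B_1$ in $Z$.
To perform an opening, put its root in $O$.
To perform a free tree, do both.
The number of clusters changes by at most $-1$, $+1$ and $0$, respectively.
Of the new points, we keep only those counted in the gains.

The excesses add up to $|B_1|-|A_2|$.
Hence the number of openings minus the number of remaining closings is at most
\[
|A_2|-|B_1|+s+\e\Theta\le-x+4\e\Theta .
\]
The total gain minus the total loss is at least $L-xg/2-\e\Theta g$.
Discard closings or openings until their numbers are equal.
Discarding a closing raises this balance by more than $2g$, and discarding an opening lowers it by less than $Kg$.
The balance ends up at least
\[
L-xg/2-\e\Theta g+2xg-4\e K\Theta g\ \ge\ \Theta g/2 .
\]

Pair the closings with the openings, and call each pair and each free tree a \emph{move}.
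A move does not increase the number of clusters, and its net gain is less than $Kg$.
The moves have total weight $O(\Theta\mu)$.
So the moves of positive net gain whose weight is $O(\mu/g)$ per unit of net gain have total net gain at least $\Theta g/4$.
Select such moves until the net gain lies between $4Ktg$ and $5Ktg$.
Performing them gives a solution of cost $O(t\mu)$, with at most $k+t$ clusters and at least $m+(3K-1)tg$ points.
If $t$ or more openings are used, cancel $t$ of them, and the solution becomes feasible.
Otherwise the losses total less than $Ktg$, so there are at most $6Ktg$ new points, and we have (G).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{tExchange}]
Apply Lemma~\ref{lDich} for $g=2^i/100$, $i=0,1,\dots$, until $g>n$, and suppose that it never returns a feasible solution.
Then either (S) occurs at scale $1/100$, or (G) occurs at some scale $g$ and (S) at scale $2g$.
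In the first case, put $B'=B$.
In the second case, we may assume $|B'|>k$.

In both cases $|B'|-|A'|\ge\tau-t\ge\tau/2$.
By Lemma~\ref{lPair}, the exchange forest of $A'$ and $B'$ has at least $\tau/4$ disjoint saving sets.
Their total weight is $O(\tau\mu)$, and together they uncover at most $\ell=|\cov(B')\setminus\cov(A')|$ points.
By Markov's inequality, at least $\tau/8\ge6t$ of them have weight $O(\mu)$ and uncover at most $16\ell/\tau$ points each.
Use $|B'|-k$ of these.
The result has at most $k$ clusters and cost $O(t\mu)$.

In the first case $16\ell/\tau\le0.64$, so no point is lost.
In the second case $\ell\le8\tau g+6Ktg\le14\tau g$, so at most $6t\cdot224g\le2Ktg$ points are lost.
The result is feasible in both cases.
\end{proof}

\begin{corollary}\label{cGood}
From a $\lambda$-good solution with $\lambda=O(U)$, one can compute a feasible solution of cost $O(U)$.
\end{corollary}

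\begin{proof}
Let $A_0$ be the good solution.
For $i\ge1$, let $\lambda_i=\lambda/2^i$ and $A_i=B_{\lambda_i}$, and put $\lambda_0=\lambda$.
Stop at the first $i\ge0$ with $|A_i|\ge k-40K^2$ or $\lambda_i\le U/n$.
If $|A_i|\le k$, then $A_i$ has cost $O(U)$, by~\eqref{eLag} or by goodness.

Otherwise let $t=|A_i|-k$ and $T=k-|A_{i-1}|\ge1$.
By~\eqref{eLag}, we have $\cost(A_i)=O(U)$ and $t\lambda_i\le\lambda_i+4U=O(U)$.
Moreover $\cost(A_{i-1})=O(T\lambda_i+U)$.
If $T<40K^2t$, then $A_{i-1}$ has cost $O(U)$.
If not, Theorem~\ref{tExchange} gives a feasible solution of cost $O(U+t\lambda_i)=O(U)$.
\end{proof}

\section{Approximation at a Stalled Price}\label{sStalled}

Let $\eta$ be a sufficiently small absolute constant whose inverse is an integer.
In this section, the constants hidden by $O(\cdot)$ do not depend on $\eta$.

\begin{theorem}\label{tStalled}
If the prices $\lambda=U/\eta$ and $\lambda'=\lambda/\eta^4$ are both stalled, one can compute a $\lambda$-good solution.
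\end{theorem}

The symbols $\alpha,\gamma,F,R,r,G$ refer to the ascent at $\lambda$, and primed symbols to the ascent at $\lambda'$.
Note that $1\le r\le4\eta G$, and similarly for $r'$ and $G'$.
The price $\lambda$ reduces the problem to one of facility location.
The price $\lambda'$ is used only to show that its optimum is rigid.

\subsection{Rigidity}

\begin{lemma}\label{lRigid}
Let $A$ satisfy $|A|\le k$ and $\cost(A)\le512\lambda(k+1-|A|)$.
Then $|\cov(A)|<m+\eta G$.
If $|A|<k$, then $|\cov(A)|<m-0.93G$.
\end{lemma}

\begin{proof}
We first compare $G$ and $G'$.
Add to $B^0_\lambda$ a cluster of $\lceil0.95G\rceil\le G$ points of $R$.
This solution has $k+1$ clusters and cost at most $2\lambda$.
Inequality~\eqref{eStall} at $\lambda'$ gives $(0.95-4\eta)\gamma'G\le\lambda'+8\lambda$.
Hence $G'\ge0.94G$.

Next, let $h=\eta^{-2}$.
Add to $B^0_{\lambda'}$ a set of $\lceil0.95G'\rceil$ points of $R'$, split into at most $h$ clusters of total cost at most $\lambda'/h=h\lambda$.
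Inequality~\eqref{eStall} at $\lambda$ gives $(0.95-4\eta)\gamma G'\le6h\lambda$.
Hence $G'\le7hG$, that is, $\gamma'\ge h\gamma/7$.

Finally, \eqref{eStall} at $\lambda'$, applied to $A$, gives
\[
(\lambda'-2048\lambda)(k-|A|)+\gamma'\big(|\cov(A)|-m\big)\le2048\lambda .
\]
So $|\cov(A)|-m\le14336\,G/h<\eta G$.
If $|A|<k$, then $m-|\cov(A)|\ge(1-4096\eta^4)G'>0.93G$.
\end{proof}

\subsection{Reduction to facility location}

Let $E=\{j:\alpha_j\le0.99\gamma\}$ and $P=X\setminus E$.
We shall cover all of $E$, and we call the points of $P$ \emph{clients}.
Let $\sigma_0$ be the least power of two that is at least $8G$.
A \emph{facility} is a star $f=(c,\sigma)$ with $\sigma\ge\sigma_0$.
Its \emph{fee} is the part of $\lambda$ that $E$ does not pay:
\[
\pi_f=\lambda-\max\Big\{\sum_{i\in S}\big(\alpha_i-\sigma d(i,c)\big)\ :\ S\subseteq E,\ |S|\le\sigma/2\Big\}\in[0,\lambda].
\]
For $J\subseteq P$, put $\conn(f,J)=\sigma D(c,J)$, and call $\pi_f+2\conn(f,J)$ the \emph{value} of $(f,J)$.
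A \emph{plan} is a list of such pairs with disjoint client sets.
Its value is the sum of their values.
We write $\Lambda=\lambda k-\alpha(E)$ and $m_P=m-|E|$.

By~\eqref{eDual}, we have
\begin{equation}\label{eFee}
0.99\gamma|J|\le\pi_f+\conn(f,J)\qquad\text{whenever }|J|\le\sigma/2 .
\end{equation}
Since $\sigma/2\ge4G$, it follows that at most $2\pi_f/\gamma$ clients have $\sigma d(j,c)\le0.49\gamma$.
Each other client costs more than $0.49\gamma$.
Thus, for every $J\subseteq P$,
\begin{equation}\label{eCount}
\gamma|J|\le2\big(\pi_f+2\conn(f,J)\big).
\end{equation}

\begin{lemma}\label{lLift}
From a plan of value $V$ serving a set $J$, one can compute a solution $A$ covering $E\cup J$ with $\lambda|A|+\cost(A)/512\le\alpha(E)+V$.
\end{lemma}

\begin{proof}
We extend the certificate on $E$ to $J$ and apply Theorem~\ref{tRound}.
Consider a pair $(f,J_f)$ with $f=(c,\sigma)$ and $J_f\neq\emptyset$.
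Let $J'$ consist of the $\min(|J_f|,\sigma/2)$ points of $J_f$ nearest to $c$.
Let $t$ be the largest number with $\sum_{j\in J'}(t-\sigma d(j,c))_+=\pi_f$.
By~\eqref{eFee}, $t\ge0.99\gamma$.
Give each $j\in J_f$ the number $\max(t,\sigma d(j,c))$ and the star $f$.
As its set, take a maximizer in the definition of $\pi_f$, together with the points of $J'$ that have $\sigma d(j,c)\le t$.
The conditions for a certificate hold.

The numbers on $J'$ add up to $\pi_f+\conn(f,J')$.
A point $j\in J_f\setminus J'$ has $\sigma d(j,c)\ge t/2$, since otherwise the sum defining $t$ would exceed $\sigma t/4>\lambda$.
So the numbers on $J_f$ add up to at most the value of the pair.
\end{proof}

It is therefore enough to find a plan of value less than $\Lambda+\lambda$ that serves $m_P$ clients.
Lemmas~\ref{lRigid} and~\ref{lLift} also give two constraints on all plans.
\begin{itemize}
\item[(R$+$)] A plan of value less than $\Lambda+\lambda$ serves fewer than $m_P+\eta G$ clients.
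\item[(R$-$)] A plan of value less than $\Lambda$ serves fewer than $m_P-0.93G$ clients.
\end{itemize}
Call a pair \emph{large} if it serves more than $0.93G$ clients, and \emph{small} otherwise.

\begin{lemma}\label{lOptPlan}
There is a plan $\mathcal P^*$ that serves at least $m_P$ clients, has value at most $\Lambda+524U$, and has total connection cost at most $64U$.
Its small pairs have total value at most $524U$.
\end{lemma}

\begin{proof}
The nonnegative numbers $\lambda+4\cost(a)-\alpha(a)$, for $a\in A^*$, add up to at most $4U$, because $\alpha(\cov(A^*))\ge\alpha(F)\ge\lambda k$.
As $\alpha(a)\le\gamma|a|$, each $a$ has at least $G/2$ points.
Serve $a\cap P$ from $(c,\sigma)$, where $c$ is given by Lemma~\ref{lBasic}(iii) and $\sigma$ is the least power of two with $\sigma\ge\max(\sigma_0,2|a|)$.
Then $\sigma\le32|a|$, so $\sigma D(c,a)\le64\cost(a)$.
The value of this pair is at most $\lambda-\alpha(a\cap E)+128\cost(a)$.
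By~\eqref{eStall},
\[
\alpha\big(E\setminus\cov(A^*)\big)\le99\sum_{j\notin\cov(A^*)}(\gamma-\alpha_j)\le396U .
\]
Summing over $a$ proves the first claim.

Suppose that the small pairs have total value above $524U$.
Then either one of them has value above $524U$, or several of them have total value in $(524U,1048U]$ and serve $O(\eta)G$ clients by~\eqref{eCount}.
Removing that pair or those pairs contradicts (R$-$).
\end{proof}

\subsection{Sites}

Let $\rho=\gamma/(1000\sigma_0)$.
By~\eqref{eFee}, a ball of radius $100\rho$ contains at most $1.2G$ clients.
A point of $X$ is \emph{dense} if at least $0.9G$ clients lie within $\rho$ of it.
Two dense points within $99\rho$ of each other share such a client, so they are within $2\rho$.
Choose a maximal set of dense points that are pairwise more than $2\rho$ apart, and call them \emph{sites}.
Sites are then more than $99\rho$ apart.
The set $N_s$ of clients within $3\rho$ of a site $s$ has between $0.9G$ and $1.2G$ points.

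For each site $s$, compute a pair $(f_s,J_s)$ that maximizes
\[
\gamma|J|-\pi_f-3\conn(f,J)
\]
over the facilities $f$ centered within $2\rho$ of $s$ and the sets $J\subseteq N_s$ with $|J|\ge0.9G$.
Write $f_s=(c_s,\sigma_s)$, $p_s=\pi_{f_s}$ and $\kappa_s=\conn(f_s,J_s)$.

In $\mathcal P^*$, a client farther than $\rho$ from the center of its facility costs at least $\gamma/1000$.
So there are only $O(\eta)G$ such clients.
Hence the center of each large pair is dense, and lies within $2\rho$ of a unique site $s$.
Let $f_s^*=(c_s^*,\sigma_s^*)$ be the facility of this pair, and let $J_s^*\subseteq N_s$ be its clients within $\rho$ of $c_s^*$.
As $|J_s^*|\ge0.9G$, no two large pairs have the same site.
Let $O^*$ be the set of sites of large pairs.
For $s\in O^*$, write $p_s^*=\pi_{f_s^*}$ and $\kappa_s^*=\conn(f_s^*,J_s^*)$.

\begin{lemma}\label{lSites}
We have $\sum_{s\in O^*}\big(|p_s-p_s^*|+\kappa_s\big)=O(U)$.
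Moreover, $p_s\ge0.8\lambda$ for every $s\in O^*$.
\end{lemma}

\begin{proof}
Consider the plan made of the pairs $(f_s^*,J_s^*)$.
Its value is at most $\Lambda+524U$.
By Lemma~\ref{lOptPlan} and~\eqref{eCount}, it serves at least $m_P-O(\eta)G$ clients.
Switching the pair at $s$ to $(f_s,J_s)$ changes the number of clients by some $u_s$ with $|u_s|\le0.3G$, and changes the value by
$v_s=p_s+2\kappa_s-p_s^*-2\kappa_s^*$.
The choice of $(f_s,J_s)$ gives
\begin{equation}\label{eSwitch}
v_s+\kappa_s\le\gamma u_s+\kappa_s^*,\qquad\text{where }\sum_s\kappa_s^*\le64U .
\end{equation}

Suppose that switching all sites with $u_s>0$ would bring the number of clients to $m_P+\eta G$ or more.
Switch them one at a time until this happens.
At most $(0.3+O(\eta))G$ clients are added, so the value stays below $\Lambda+\lambda$ by~\eqref{eSwitch}.
This contradicts (R$+$).
Hence $\sum_s(u_s)_+=O(\eta)G$, and $\sum_s(v_s+\kappa_s)_+=O(U)$.

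Suppose now that $\sum_s(-v_s)_+>524U$.
If a single site has $v_s<-524U$, switching it loses at most $0.3G$ clients.
Otherwise we can switch a set of sites with $\sum v_s\in[-1048U,-524U)$, which loses $O(\eta)G$ clients by~\eqref{eSwitch}.
Both cases contradict (R$-$).
The two bounds together give $\sum\kappa_s=O(U)$ and $\sum|v_s|=O(U)$, which proves the first claim.
The second follows from~\eqref{eFee} applied to $(f_s,J_s)$.
\end{proof}

We can thus pay $p_s$ exactly for each site that we use, and approximate everything else.
To allow a smaller multiplier at a site, define a \emph{variant} $(c_s,\sigma)$ of $s$ for each power of two $\sigma\in[\sigma_0,\sigma_s]$.
Its fee is
\[
o(s,\sigma)=\min_{c\in X}\Big((\pi_{(c,\sigma)}-p_s)_++G\sigma\,d(c,c_s)\Big)\le\lambda .
\]
Note that $o(s,\sigma_s)=0$.

\begin{lemma}\label{lVariant}
\begin{enumerate}
\item[(a)] If variants of $s$ serve a set of clients at total fees and service costs $y$, then one facility serves the same set with value at most $p_s+10y$.
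\item[(b)] The clients of each large pair of $\mathcal P^*$ can be served by a variant of its site, at fees and service costs that total $O(U)$ over all large pairs.
\end{enumerate}
\end{lemma}

\begin{proof}
For (a), move all the clients to the variant in use with the least $\sigma$.
Let $o$ be its fee and $\kappa$ the resulting service cost, so that $o+\kappa\le y$.
By~\eqref{eCount}, there are at most $(2\lambda+4\kappa)/\gamma$ clients.
Moving them to the center $c$ that attains $o$ costs at most $o/G$ each, hence at most $2o+4\kappa$ in all.
The value is then at most $p_s+5o+10\kappa$.

For (b), use $\sigma=\min(\sigma_s,\sigma_s^*)$.
The sets $J_s$ and $J_s^*$ share at least $0.6G$ clients, so
$0.6\,G\sigma\,d(c_s,c_s^*)\le\kappa_s+\kappa_s^*$.
The fee is zero, or at most $|p_s^*-p_s|+G\sigma\,d(c_s,c_s^*)$.
By~\eqref{eCount}, the pair has at most $3G$ clients, and moving them to $c_s$ adds at most $5(\kappa_s+\kappa_s^*)$.
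Lemma~\ref{lSites} bounds the sum.
\end{proof}

\subsection{Proof of Theorem~\ref{tStalled}}

The remaining difficulty is that a client may be close to several sites.
The closest pair formed by a used site and an unused site resolves it: the unused site has enough spare clients to replace all long assignments.

\begin{proof}
Assume first that $O^*$ is neither empty nor the set of all sites.
Guess a closest pair $s_1\in O^*$, $s_2\notin O^*$, and let $\Delta=d(s_1,s_2)>99\rho$.
Join two sites when their distance is less than $\Delta$, and call the connected components \emph{blocks}.
Each block is contained in $O^*$ or disjoint from it.
The \emph{territory} of a block is the set of clients within $\Delta/4$ of one of its sites.
These territories are at least $\Delta/2$ apart.
The other clients form one more territory, whose block is empty.

Guess the number $q_0$ of clients that $\mathcal P^*$ serves from a distance above $\Delta/10$.
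Then $q_0\sigma_0\Delta\le640U$, and so $q_0=O(\eta)G$.
Remove these clients from $\mathcal P^*$.
The remaining clients of a large pair lie in the territory of its site.
Those of a small pair lie in at most two territories.

For each territory, each state \emph{open} or \emph{closed} of its block, and each $q$, apply Lemma~\ref{lFL} to serve $q$ clients of the territory.
All facilities are available at their fees $\pi_f$.
If the block is open, the variants of its sites are available as well.
Let $y$ be the cost found.
The \emph{score} of this option is $10y$, plus the sum of $p_s$ over the block if it is open.

By dynamic programming over the total number of clients, choose one option per territory so that at least $m_P-q_0$ clients are served and the total score is minimum.
We require the block of $s_1$ to be open, and the block of $s_2$ to be closed with $y\le0.1\lambda$.
Consider the options that match the states and the counts of $\mathcal P^*$.
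By Lemmas~\ref{lFL}, \ref{lOptPlan} and~\ref{lVariant}(b), their costs $y$ total $O(U)$, so they meet the requirements.
Also $\sum_{s\in O^*}p_s\le\Lambda+O(U)$ by Lemmas~\ref{lOptPlan} and~\ref{lSites}.
The minimum score is therefore at most $\Lambda+O(U)$.

Turn the chosen options into a plan.
At every open site other than $s_1$, use Lemma~\ref{lVariant}(a).
At $s_1$, use the facility $(c_{s_1},\sigma_0)$ in place of the variants.
This raises no service cost, and its fee is at most $\lambda\le p_{s_1}+0.2\lambda$.
The plan has value at most $\Lambda+0.2\lambda+O(U)$.

By~\eqref{eCount}, it serves at most $0.4G$ clients in the territory of $s_2$.
So at least $0.5G\ge q_0$ clients of $N_{s_2}$ are unserved.
They lie within $2\Delta$ of $c_{s_1}$.
Serving $q_0$ of them from $(c_{s_1},\sigma_0)$ adds at most $4q_0\sigma_0\Delta=O(U)$ to the value.
The plan now serves at least $m_P$ clients, and its value is less than $\Lambda+\lambda$ because $U=\eta\lambda$.
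Lemma~\ref{lLift} turns it into a $\lambda$-good solution.

If $O^*$ is empty or contains every site, use a single block containing all the sites, with territory $P$.
The same argument applies with $q_0=0$ and without $s_1$ and $s_2$.
There are polynomially many guesses in all, and we can check whether each resulting solution is $\lambda$-good.
\end{proof}

Theorem~\ref{tMain} follows by combining the three main steps.

\begin{proof}[Proof of Theorem~\ref{tMain}]
Fix $\eta$ and run the ascent at the prices $U/\eta$ and $U/\eta^5$.
If one of them is not stalled, Lemma~\ref{lStall} gives a good solution at that price.
If both are stalled, Theorem~\ref{tStalled} gives one.
Since $\eta$ is an absolute constant, Corollary~\ref{cGood} then gives a feasible solution whose cost is at most a constant times $\OPT$.
\end{proof}

In the balanced $k$-median problem, a cluster $C$ costs $|C|\min_{c\in X}D(c,C)$.
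By Lemma~\ref{lBasic}(iii), this lies between $\cost(C)$ and $2\cost(C)$.

\begin{corollary}
Metric balanced $k$-median with outliers has a deterministic polynomial-time constant-factor approximation that respects both $k$ and $m$.
\end{corollary}

\section{Conclusion}

We have shown that metric min-sum clustering with outliers can be approximated within a constant factor without violating either budget.
In view of the hardness result of~\cite{CKL}, a constant is the best possible order.
Our constant is very large, and the algorithm is not intended for practical use.
Finding a moderate constant, and treating squared Euclidean distances with exact budgets, are natural next steps.

The perturbed distances play the same role here as in sparse filtrations.
Each point carries in advance the error of all its future replacements, so the replacements themselves cost nothing.
This may be useful for other objectives in which the cost of a point depends on the size of its cluster.

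\begin{thebibliography}{10}

\bibitem{BOR}
Sandip Banerjee, Rafail Ostrovsky, and Yuval Rabani.
\newblock Min-sum clustering (with outliers).
\newblock In {\em APPROX/RANDOM}, 2021. arXiv:2011.12169.

\bibitem{BCR}
Yair Bartal, Moses Charikar, and Danny Raz.
\newblock Approximating min-sum $k$-clustering in metric spaces.
\newblock In {\em STOC}, pages 11--20, 2001.

\bibitem{BFSS}
Babak Behsaz, Zachary Friggstad, Mohammad~R. Salavatipour, and Rohit Sivakumar.
\newblock Approximation algorithms for min-sum $k$-clustering and balanced $k$-median.
\newblock {\em Algorithmica}, 81, 2019.

\bibitem{BCOS}
Micka\"el Buchet, Fr\'ed\'eric Chazal, Steve~Y. Oudot, and Donald~R. Sheehy.
\newblock Efficient and robust persistent homology for measures.
\newblock arXiv:1306.0039, 2013.

\bibitem{CKMN}
Moses Charikar, Samir Khuller, David~M. Mount, and Giri Narasimhan.
\newblock Algorithms for facility location problems with outliers.
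\newblock In {\em SODA}, 2001.

\bibitem{CCM}
Fr\'ed\'eric Chazal, David Cohen-Steiner, and Quentin M\'erigot.
\newblock Geometric inference for probability measures.
\newblock {\em Foundations of Computational Mathematics}, 11(6):733--751, 2011.

\bibitem{Chen}
Ke~Chen.
\newblock A constant factor approximation algorithm for $k$-median clustering with outliers.
\newblock In {\em SODA}, 2008.

\bibitem{CKL}
Vincent Cohen-Addad, Karthik C.~S., and Euiwoong Lee.
\newblock On approximability of clustering problems without candidate centers.
\newblock In {\em SODA}, 2021. arXiv:2010.00087.

\bibitem{FKKR}
W.~Fernandez de~la Vega, Marek Karpinski, Claire Kenyon, and Yuval Rabani.
\newblock Approximation schemes for clustering problems.
\newblock In {\em STOC}, 2003.

\bibitem{GH}
Nili Guttmann-Beck and Refael Hassin.
\newblock Approximation algorithms for min-sum $p$-clustering.
\newblock {\em Discrete Applied Mathematics}, 89, 1998.

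\bibitem{JV}
Kamal Jain and Vijay~V. Vazirani.
\newblock Approximation algorithms for metric facility location and $k$-median problems using the primal-dual schema and Lagrangian relaxation.
\newblock {\em Journal of the ACM}, 48(2):274--296, 2001.

\bibitem{KLRSZ}
Karthik C.~S., Euiwoong Lee, Yuval Rabani, Chris Schwiegelshohn, and Samson Zhou.
\newblock A fixed parameter sublinear time approximation scheme for metric min-sum clustering.
\newblock arXiv:2610.15148, 2026.

\bibitem{KLS}
Ravishankar Krishnaswamy, Shi Li, and Sai Sandeep.
\newblock Constant approximation for $k$-median and $k$-means with outliers via iterative rounding.
\newblock In {\em STOC}, 2018.

\bibitem{LS}
Shi Li and Ola Svensson.
\newblock Approximating $k$-median via pseudo-approximation.
\newblock {\em SIAM Journal on Computing}, 45(2):530--547, 2016.

\bibitem{SG}
Sartaj Sahni and Teofilo Gonzalez.
\newblock P-complete approximation problems.
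\newblock {\em Journal of the ACM}, 23(3):555--565, 1976.

\bibitem{Sheehy}
Donald~R. Sheehy.
\newblock Linear-size approximations to the Vietoris--Rips filtration.
\newblock {\em Discrete \& Computational Geometry}, 49(4):778--796, 2013.

\end{thebibliography}

\end{document}
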